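\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_{\mathrm m}}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cW{\mathcal W}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cL{\mathcal L}
\newcommand\cT{\mathcal T}
\newcommand\cO{\mathcal O}
\newcommand\fS{\mathfrak S}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fj{\mathfrak j}
\newcommand\bA{\mathbf A}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
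\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title{Sextic fields with squarefree discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are $\gg X$ sextic fields with squarefree discriminant up to $X$, which is the conjectured order of magnitude, and that there are at most $X^{1+o(1)}$. As an application, the average number of unramified $A_6$-extensions of a quadratic field is bounded away from zero.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic question about number fields is how often their discriminant $\Delta_K$ is squarefree. Write $N_n(X)$ for the number of isomorphism classes of fields of degree $n$ with $\Delta_K$ squarefree and $|\Delta_K|\leq X$. The work of Davenport and Heilbronn~\cite{DH} from $1971$ shows that $N_3(X)$ is asymptotic to a positive multiple of $X$. In $2014$ Bhargava~\cite{Bsieve} proved the same for $N_4(X)$ and $N_5(X)$, building on his counts of quartic and quintic fields~\cite{B4,B5}. In higher degree the known bounds are far apart. Bhargava, Shankar and Wang~\cite{BSW1,BSW2} showed that $N_n(X)\gg X^{1/2+1/(n-1)}$. Schmidt's upper bound~\cite{Schmidt} was improved by Anderson et al.~\cite{Anderson} and by Bhargava--Shankar--Wang~\cite{BSW3}. For $n=6$ these results give
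\[
X^{7/10}\ll N_6(X)\ll X^{61/32+\epsilon}.
\]

Bhargava's heuristics~\cite{Bmass,Bsieve} predict that $N_n(X)$ grows linearly for every $n$. We prove the predicted lower bound in degree six, and show that its exponent is the true one.

\begin{theorem}\label{t:main}
Fix $\epsilon>0$. For all sufficiently large $X$ we have
\[
X\ll N_6(X)\ll_\epsilon X^{1+\epsilon}.
\]
\end{theorem}

We do not obtain an asymptotic formula, nor do we remove the $\epsilon$ from the upper bound.

\begin{remark}[Idea of the proof of Theorem~\ref{t:main}]
Fields of degree at most five are parametrised by prehomogeneous vector spaces~\cite{WY}, the quintic one coming from $E_8$. We use instead a stack of $E_8$-bundles on $\PP^1$ with parahoric structure at three points. The proof has three parts.
\begin{itemize}
\item Borovik's subgroup $A_5\times S_6$ of $E_8(\CC)$ shows that, outside codimension two, this is the stack of sextic rings with at most one double point.
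\item An explicit chart, together with mixing on $E_8(\Z)\backslash E_8(\R)$, produces $\gg X$ integral points, with a small positive level of distribution $X^\delta$.
\item We sieve. Primes below $X^\delta$ are handled by the level of distribution. For the others we use that an integer of size $X^{O(1)}$ has only boundedly many prime factors above $X^\delta$. This dichotomy is familiar from Erd\H os's bound for divisor sums~\cite{Erdos} and from its use for class groups by Chan--Koymans--Pagano--Sofos~\cite{CKPS}. Here it lets us run Ekedahl's sieve~\cite{Ekedahl} in boxes of \emph{bounded} size.
\end{itemize}
Orders of large index are removed with the upper bound. That bound comes from a descent by Hecke modifications, in the spirit of the reduction theory and Eisenstein series of loop groups~\cite{Garland,Kapranov}.
\end{remark}

\subsection{Local conditions}
Theorem~\ref{t:main} is the case $S_0=\{\infty\}$ of the next two results.

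\begin{theorem}\label{t:lower}
Let $S_0$ be a finite set of places of $\Q$ and fix a sextic \'etale $\Q_v$-algebra $K_v$ for each $v\in S_0$. For large $X$ there are $\gg X$ sextic $S_6$-fields $K$ such that $|\Delta_K|\leq X$, such that $K\otimes\Q_v\cong K_v$ for all $v\in S_0$, and such that $p^2\nmid\Delta_K$ for all $p\notin S_0$.
\end{theorem}

\begin{theorem}\label{t:upper}
Let $S_0$ be a finite set of places of $\Q$ and fix $\epsilon>0$. The number of sextic fields $K$ with $|\Delta_K|\leq X$ and $p^2\nmid \Delta_K$ for all $p\notin S_0$ is $O(X^{1+\epsilon})$.
\end{theorem}

\subsection{Unramified extensions of quadratic fields}
For a quadratic field $k$, let $e(k)$ be the number of $A_6$-extensions of $k$ that are unramified at all places and have Galois group $S_6$ over $\Q$. The non-abelian Cohen--Lenstra heuristics~\cite{Bsieve,Wood} predict that $e(k)$ has a positive constant average.

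\begin{theorem}\label{t:unram}
For large $X$ we have
\[
\sum_{0<\Delta_k\leq X}e(k)\gg X
\qquad\text{and}\qquad
\sum_{0<-\Delta_k\leq X}e(k)\gg X.
\]
\end{theorem}

\begin{notation}
Let $G$ be the split group of type $E_8$ over $\Z$, with Lie algebra $\fg$, Borel subgroup $B$ and maximal torus $T\subset B$. The simple roots $\alpha_1,\dots,\alpha_8$ are numbered as in Bourbaki, $\theta$ is the highest root and $\alpha_0=-\theta$. We identify roots and coroots in $\mathfrak a=X_*(T)\otimes\R$ by the invariant form with $(\alpha,\alpha)=2$, so that $\sum_\alpha\alpha(\lambda)^2=60(\lambda,\lambda)$. The tangent bundle is denoted by $\cT$.
\end{notation}

\subsection*{Structure of the paper}
Section~\ref{s:pre} lists the results that we quote and proves two elementary lemmas. Section~\ref{s:rings} relates sextic rings to $E_8$-bundles. Theorem~\ref{t:upper} is proved in \S\ref{s:upper}, and Theorems~\ref{t:lower} and~\ref{t:unram} in \S\ref{s:lower}.

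\section{Prerequisite lemmas}\label{s:pre}

\subsection{Parahoric bundles}
Mark the points $x_1=\infty$, $x_2=0$, $x_3=1$ on $\PP^1_\Q$. Let $I=(I_1,I_2,I_3)$ be a triple of proper subsets of $\{0,\dots,8\}$. Consider the group scheme on $\PP^1_\Q$ that equals $G$ away from the $x_i$ and is the standard parahoric of type $I_i$ at $x_i$. The reductive quotient $G_{I_i}$ of its fibre at $x_i$ has simple roots $\alpha_j$, $j\in I_i$. Let $\Bun(I)$ be the stack of torsors under this group scheme.

Write $\hat\jmath$ for the complement of $\{j\}$. Type $\hat0$ imposes no structure, and type $\emptyset$ is a Borel reduction of the fibre, which we call a \emph{flag}. Put
\[
\cX=\Bun(\hat1,\hat2,\hat5),\qquad
\cY=\Bun(\emptyset,\emptyset,\emptyset),\qquad
\cW=\Bun(\emptyset,\emptyset,\hat0).
\]
The groups $G_{\hat1},G_{\hat2},G_{\hat5}$ have types $D_8,A_8,A_4^2$ and dimensions $120,80,48$.

The following facts are standard. See~\cite{Heinloth,LaSo,Zhu} for (i)--(iii), \cite{BS} for (iv) and \cite[\S1]{HNY} for (v).

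\begin{lemma}\label{l:bun}\
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The stack $\Bun(I)$ is smooth, geometrically irreducible and locally of finite type. Its dimension is $-248+\frac12\sum_i(248-\dim G_{I_i})$. In particular $\dim\cX=0$.
\item If $I_i=\emptyset$, the $T$-torsor at $x_i$ gives line bundles $\cL_{i,\chi}$, additive in $\chi\in X^*(T)$. Enlarging $I_i$ from $\emptyset$ to $I_i'$ gives the bundle of full flag varieties of the $G_{I_i'}$-torsor at $x_i$. We choose signs so that its relative tangent bundle is filtered by the $\cL_{i,\alpha}$, with $\alpha$ running over the positive roots of $G_{I_i'}$.
\item The central charge embeds $\Pic(\cX_\CC)$ in $\Z$. Every central charge is divisible by the coefficients $2,3,5$ of $\alpha_1,\alpha_2,\alpha_5$ in $\theta$. The anticanonical bundle has central charge $60$.
\item Let $\Gamma\cong A_5$ act on a second projective line, with quotient map branched to orders $2,3,5$ over $x_1,x_2,x_3$. Then $\cX_\CC$ is the stack of $\Gamma$-equivariant $G$-bundles on this line for which elements of order $2,3,5$ act on the fibres at their fixed points with centralisers of type $D_8,A_8,A_4^2$ respectively.
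\item An open substack of finite type of $\cW$ has finitely many $\Q$-points up to isomorphism. Each has automorphism group $T\ltimes U'$ with $U'$ unipotent, where the quotient $T$ records the action on the $T$-torsor at $x_1$.
\end{enumerate}
\end{lemma}

The first assertion below is due to Borovik~\cite{Borovik}; see also~\cite{LiSe,FG}. The second holds for any $A_5$ with finite centraliser, see~\cite[\S\S1.5--1.10]{Lusztig}.

\begin{lemma}[Borovik]\label{l:borovik}
The group $G(\CC)$ has a subgroup isomorphic to $A_5$ whose centraliser is isomorphic to $S_6$. The elements of order $2,3,5$ of this $A_5$ have centralisers of type $D_8,A_8,A_4^2$ in $G$.
\end{lemma}

\begin{lemma}[Raghunathan--Ramanathan~\cite{RR}]\label{l:RR}
Over a field $k$ of characteristic zero, every torsor on $\A^1_k$ under a connected reductive $k$-group is pulled back from $k$.
\end{lemma}

\subsection{Mixing}\label{s:mixing}
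Let $\varpi$ be the fundamental coweight dual to $\alpha_1$. It grades $\fg$ in degrees $-2,\dots,2$, and $\fg_0,\fg_1,\fg_2$ have dimensions $92,64,14$. Let $P=LU$ be the parabolic subgroup with Lie algebra $\fg_0+\fg_1+\fg_2$, and let $U_2=\exp\fg_2$ be the centre of $U$.

Let $G(m)\subset G(\Z)$ be the principal congruence subgroup of level $m$. We give $G(m)\backslash G(\R)$ and $[U]_m=(U(\R)\cap G(m))\backslash U(\R)$ their invariant probability measures.

\begin{lemma}\label{l:mix}
There are absolute constants $C,\kappa>0$ and a $C^r$-norm $\mathcal S$, with $r$ absolute, such that the following holds for all $m\geq1$. Let $f,f'$ be smooth functions on $G(m)\backslash G(\R)$ that are constant outside a compact set.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $\int f=0$ then $\int f(xg)f'(x)\,dx\ll\|g\|^{-\kappa}\mathcal S(f)\mathcal S(f')$ for all $g\in G(\R)$.
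\item For $0<s\leq1$ and $b$ in a fixed compact subset of $L(\R)$,
\[
\int_{[U]_m}f(ub\varpi(s))\,du=\int f+O(m^Cs^\kappa\mathcal S(f)).
\]
\end{enumerate}
\end{lemma}

Part (i) is the decay of matrix coefficients, which is uniform over all unitary representations of $G(\R)$ without fixed vectors~\cite{Oh}. Part (ii) follows from it by the thickening argument of~\cite[\S2.4]{KM}. The lattice enters that argument only through (i), its covolume, which is $O(m^{248})$, and the injectivity radius along $[U]_mb$, which does not decrease in covers.

\subsection{Two elementary lemmas}
The first is Ekedahl's argument~\cite{Ekedahl}, arranged so that the box may be tiny compared with the coefficients.

\begin{lemma}\label{l:sieve}
Fix $n,d,C,\delta>0$ and let $1\leq M\leq X^\delta$. Let $V\subset\A^n_\Z$ be defined by at most $d$ polynomials of degree at most $d$, with coefficients at most $X^C$ in absolute value. Assume that $V_\Q$ and all $V_{\F_p}$ with $p>X^\delta$ have codimension at least two. Then
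\[
\#\{a\in(\Z\cap[1,M])^n: a\bmod p\in V(\F_p)\text{ for some }p>X^\delta\}\ll M^{n-1},
\]
where the implied constant depends only on $n,d,C,\delta$.
\end{lemma}

\begin{proof}
For $n=1$ the set is empty. For $n\geq2$ write $a=(a',a_n)$, and let $V'\subset\A^{n-1}_\Z$ be the locus over which the whole line lies in $V$. It satisfies hypotheses of the same kind. By induction, $O(M^{n-2})$ vectors $a'$ lie on $V'$ modulo some $p>X^\delta$. The projection of $V_\Q$ lies in a hypersurface of bounded degree, which contains a further $O(M^{n-2})$ vectors $a'$.

For any other $a'$, the defining polynomials restricted to the line above $a'$ have no common complex root. By Cramer's rule the ideal that they generate contains a non-zero integer of size $X^{O(1)}$. Hence they have a common root modulo only $O(1)$ primes $p>X^\delta$. They do not all vanish identically modulo such a prime, so each prime accounts for $O(1)$ values of $a_n\in[1,M]$.
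\end{proof}

The second is a stable form of the numbers game of Mozes~\cite{Mozes}. Given $\tau>0$, a \emph{move} from a position $u\in\mathfrak a$ is as follows. We choose $j\in\{0,\dots,8\}$ with $\alpha_j(u)\geq\tau$. An opponent then replaces $u$ by any point within distance $\tau$ of the segment
\begin{equation}\label{e:segment}
\{u-t\alpha_j:\ \alpha_j(u)/2\leq t\leq\alpha_j(u)\}.
\end{equation}

\begin{lemma}\label{l:game}
For all $r,\eta>0$ there exist $\tau>0$ and $\ell\geq1$ with the following property. From any position with $|u|\leq r$ we can force, in at most $\ell$ moves, a position with $\alpha_j(u)\geq-\eta$ for $1\leq j\leq8$.
\end{lemma}

\begin{proof}
Suppose first that the reply is always the reflection $u-\alpha_j(u)\alpha_j$. Let $w=s_{j_1}\cdots s_{j_q}$ be a reduced word in the affine Weyl group, with linear part $\bar w$. Playing $j_1,\dots,j_q$ leads to $\bar w^{-1}u$. The values of $\alpha_j$ met on the way are the numbers $\beta(u)$, where $\beta$ runs over the linear parts of the affine roots that are positive on the fundamental alcove and negative on its image under $w$.

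Choose $\bar w$ so that $\bar w^{-1}u$ is dominant, and choose the translation part of $w$ within $O(1)$ of $-Yu$. Then every such $\beta$ satisfies $Y\beta(u)\geq-O(1)$, so $\beta(u)\geq0$ when $Y$ is large. Steps with $\beta(u)=0$ do not change the position and can be omitted. Thus every $u$ has a sequence of reflections, each at a strictly positive $\alpha_j$, that ends in a dominant position.

Now $|u-t\alpha_j|^2=|u|^2-2t(\alpha_j(u)-t)$, so a reply that lowers $|u|^2$ only slightly is close to the reflection. Hence each $u_0$ has a neighbourhood and a constant $c>0$ with the following property, for all small $\tau$. Starting in that neighbourhood, we can follow the sequence of $u_0$ until we have either won or lowered $|u|^2$ by $c$. Finitely many such neighbourhoods cover the ball of radius $r$, so $c$, $\tau$ and the length of the sequences can be chosen uniformly. We therefore win after at most $1+r^2/c$ rounds.
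\end{proof}

\section{Sextic rings}\label{s:rings}

\subsection{Framings}
Let $J$ be the group of $k$-jets of maps from $\PP^1$ to $G$ at the point $-1$, and let $\fj$ be its Lie algebra. It is a semidirect product of $G$ and a unipotent group, so $\det\Ad=1$ on $J$.

For an open substack $\cU\subset\Bun(I)$ of finite type, let $\widetilde\cU$ classify points of $\cU$ together with a trivialisation to order $k$ at $-1$. We always take $k$ large in terms of the finitely many $\cU$ under consideration. Then $\widetilde\cU$ is a smooth separated algebraic space, and a quasi-projective scheme when $\cU\subset\cW$. We have $\cU=[\widetilde\cU/J]$, and the flag bundles of Lemma~\ref{l:bun}(ii) lift to $J$-equivariant ones. The derivative of the action is a map
\[
a\colon\fj\otimes\cO\to\cT,
\]
whose kernel and cokernel at a point are $H^0$ and $H^1$ of the adjoint bundle. Since $\dim\cX=0$, its determinant $\Theta$ is a section of the anticanonical bundle of $\cX$.

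\subsection{The parametrisation}
Let $\fS$ be the stack over $\Z[1/30]$ of locally free commutative algebras of rank six whose geometric fibres have at least five points. It is smooth, and it contains the stack $BS_6$ of \'etale algebras. The complement of $BS_6$ is a smooth divisor, cut out by the discriminant. Over $\CC$ this divisor has the single point $\CC[x]/(x^2)\times\CC^4$, with automorphism group $\Gm\times S_4$ and versal deformation $x^2=t$.

\begin{theorem}\label{t:param}
The stack $\fS_\Q$ is isomorphic to an open substack of $\cX$ whose complement has codimension at least two. On this substack $\Theta$ and the discriminant have the same divisor.
\end{theorem}

\begin{proof}
We work over $\CC$ until Step 4.

\emph{Step 1: the boundary is one reduced divisor.}
By Lemmas~\ref{l:bun}(iv) and~\ref{l:borovik}, the trivial bundle with Borovik's action of $\Gamma$ is a point of $\cX$ with automorphism group $S_6$. As $\cX$ is irreducible of dimension zero, this point is open and equals the locus $\Theta\neq0$. Units on $BS_6$ are constant, so the components $D_i$ of $\Theta=0$ fit in an exact sequence
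\[
0\to\bigoplus_i\Z D_i\to\Pic(\cX)\to\Pic(BS_6)=\Z/2\Z\to0.
\]
By Lemma~\ref{l:bun}(iii) the middle group is infinite cyclic. So there is exactly one component $D$, and its class is twice a generator. Its central charge is therefore a multiple of $60$, and hence $\Theta$ vanishes to order one along $D$.

A square root of $\cO(D)$ defines a double cover of $\cX$ branched along $D$. Its restriction to $BS_6$ must be the sign cover. Hence the monodromy $g\in S_6$ around $D$ is an odd permutation.

\emph{Step 2: the general point of $D$.}
Let $E$ be the equivariant bundle at a general point of $D$, let $A$ be its group of equivariant automorphisms, and let $\mathcal N$ be the normal line to $D$. As $\det a$ has a simple zero, the kernel of $a$ at this point is a line $\CC\xi$. Thus $\dim A=1$, the point $E$ is open in $D$, and
\[
H^0(\ad E)^\Gamma=\CC\xi,\qquad H^1(\ad E)^\Gamma=\mathcal N.
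\]
Let $t$ be a local equation for $D$ on the framed space. All vector fields from $\fj$ are tangent to $D$, and $\xi$ vanishes at our point. So $d\Theta$ is a multiple of $d(\xi t)$ there. It follows that $\xi$ acts non-trivially on $\mathcal N$, and therefore $A^\circ\cong\Gm$.

By Grothendieck's theorem the underlying bundle of $E$ is induced from $\cO(1)$ by a cocharacter $\mu$, and $\mu\neq0$ because $\mathcal N\neq0$. The reductive quotient of $H^0(\ad E)$ contains $d\mu$ as a canonical central element. This element is $\Gamma$-invariant, so it lifts to $H^0(\ad E)^\Gamma$. After conjugation, $A^\circ$ is therefore the image of a primitive cocharacter $\lambda$ with $\mu=c\lambda$ for an integer $c\geq1$. The weights of $\lambda$ give an equivariant decomposition
\[
\ad E=\bigoplus_i\cV_i,\qquad \cV_i\text{ a sum of copies of }\cO(ci).
\]
The line $\mathcal N$ has weight $-\alpha(\lambda)$ for some root $\alpha$. Hence
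\[
\alpha(\lambda)=\sum_i i\left(\dim H^0(\cV_i)^\Gamma-\dim H^1(\cV_i)^\Gamma\right).
\]
We evaluate the right-hand side by averaging the holomorphic Lefschetz formula over $\Gamma$. The identity contributes
\[
\frac1{60}\sum_i i(ci+1)\operatorname{rk}\cV_i=c(\lambda,\lambda).
\]
An element $\gamma\neq1$ contributes, at each fixed point, a multiple of the trace of $\gamma\circ\ad(d\lambda)$ on the fibre. This trace is zero, because $d\lambda$ lies in the Lie algebra of the centraliser of $\gamma$, which is semisimple and so acts with trace zero on each eigenspace of $\gamma$. We obtain
\[
c(\lambda,\lambda)=\alpha(\lambda)\leq\sqrt{2(\lambda,\lambda)}.
\]
Since $(\lambda,\lambda)\geq2$, this forces $c=1$ and $\lambda=\alpha$.

\emph{Step 3: a transversal family.}
The centraliser of $\lambda(-1)$ in $G$ is $G'=(E_7\times\SL_2)/\mu_2$, and $\lambda$ is the diagonal torus of $\SL_2$. The binary icosahedral group $\widetilde\Gamma\subset\SL_2$ acts on $\cO(1)$. The equivariant structure of $E$ commutes with $\lambda$, so it differs from this action by a homomorphism $\rho$ from $\widetilde\Gamma$ to the centraliser of $\lambda$. As $\widetilde\Gamma$ is perfect, $\rho$ takes values in $E_7$.

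Replace the $\SL_2$-bundle $\cO(-1)\oplus\cO(1)$ by the extension with class $t\in H^1(\cO(-2))=\CC$, which is equivariant. We get a family $E_t$ in $\cX$, transversal to $D$ at $E_0=E$. For $t\neq0$ this is the Euler extension. So $E_t$ is then the trivial bundle, and $\widetilde\Gamma$ acts through $\rho$ and its standard representation. The elements $\lambda(e^{i\vartheta})$ with $0\leq\vartheta\leq\pi$ identify $E_1$ with the $E_t$ along the unit circle. Hence $g=\lambda(-1)$ is an involution. Being odd, it has a centraliser of order $48$ in $S_6$.

This centraliser is the centraliser of $\Gamma$ in $G'$. As $\widetilde\Gamma$ is perfect and irreducible in $\SL_2$, it lies in $E_7$ and commutes with $\rho$. It therefore acts on the whole family over the identity of the base. Writing $A'$ for the finite kernel of the action of $A$ on $\mathcal N$, we conclude that
\begin{equation}\label{e:48}
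\#A'\geq48.
\end{equation}

\emph{Step 4: the sextic cover.}
The outer automorphism of $S_6$ exchanges the two classes of odd involutions, so we may regard $g$ as a transposition. For each point with $\Theta\neq0$, take the subgroups of index six of its automorphism group that meet the class of $g$. These are the six point stabilisers, so they form an \'etale cover of degree six. It is defined over $\Q$: the class of $g$ is Galois stable, because $D$ is the only boundary component and $g$ has order two.

Let $\cX^\circ$ be the union of the open point of $\cX$ and the open point of $D$. Its complement has codimension at least two. By Abhyankar's lemma, the normalisation of $\cX^\circ$ in our cover is finite flat and simply branched along $D$. This gives a morphism $\phi\colon\cX^\circ\to\fS_\Q$ under which the discriminant has divisor $D$. It is bijective on $\CC$-points and is an isomorphism over $BS_6$.

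At $E$ it identifies the one-dimensional deformation spaces. So the homomorphism $A\to\Gm\times S_4$ is compatible with the surjective characters by which these groups act on them, and it maps $A'$ into $\{\pm1\}\times S_4$. Near a framing of $E$, the fixed locus of the finite group $A'$ is smooth and is not contained in $D$. Along this locus $A'$ acts faithfully on the \'etale fibres of the sextic algebra. Representations of a finite group are locally constant in families, so $A'$ also acts faithfully on the fibre at $E$. By~\eqref{e:48}, $A\to\Gm\times S_4$ is an isomorphism. Thus $\phi$ is \'etale, and it is bijective on points and on automorphism groups. It is therefore an isomorphism.
\end{proof}

From now on we regard $\fS_\Q$ as a substack of $\cX$.

\begin{lemma}\label{l:flags}
Over a field of characteristic zero, every sextic \'etale algebra is the image of a point of $\cY$ defined over that field.
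\end{lemma}

\begin{proof}
The trivial bundle with three general rational flags maps to some \'etale algebra $K_0$. Let $K_1$ be any other. The monic polynomials defining $K_i$ are Zariski dense, and the sextics with fewer than five distinct roots have codimension two. So we can choose $f_i$ defining $K_i$ such that the pencil $(1-t)f_0+tf_1$ gives a morphism $\A^1\to\fS_\Q\subset\cX$. The resulting torsors under $G_{\hat1},G_{\hat2},G_{\hat5}$ are constant by Lemma~\ref{l:RR}. They have flags at $t=0$, hence also at $t=1$.
\end{proof}

\section{Upper bounds}\label{s:upper}

\subsection{Masses and degrees}\label{s:mass}
Each argument below involves finitely many spaces, morphisms and vector bundles of finite type over $\Q$. We spread them out, together with the properties proved above, over $R=\Z[1/N]$ for a sufficiently divisible $N$. Let $S$ consist of $\infty$ and the primes dividing $N$, and put $\Q_S=\prod_{v\in S}\Q_v$. We always assume that $S\supset S_0$.

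\begin{definition}
For a framed space $Z=\widetilde\cU$, let $\bA(Z)$ be the quotient of $J(\Q_S)\times Z(R)$ by the relation $(j,z)\sim(j\gamma^{-1},\gamma z)$ for $\gamma\in J(R)$. Haar measure times counting measure induces a measure on $\bA(Z)$, which we call \emph{mass}. A subset is \emph{bounded} if the points $jz$ lie in a compact subset of $Z(\Q_S)$.
\end{definition}

Let $\pi\colon Z'\to Z$ be a flag bundle. By properness, the fibre of $\bA(Z')\to\bA(Z)$ over $(j,z)$ is the set of rational points of $\pi^{-1}(z)$, and preimages of bounded sets are bounded. The mass of a subset of $\bA(Z')$ is the integral over $\bA(Z)$ of the number of its points in each fibre.

Let $\cV$ be a $J$-equivariant vector bundle on $Z$, with continuous norms over $Z(\Q_v)$ for $v\in S$. At a point $(j,z)$ the space $\cV_z\otimes\Q$ has a norm at every place: the lattice norm for $p\notin S$, and $e\mapsto\|j_ve\|$ for $v\in S$. For a subspace $V$ with basis $e_1,\dots,e_d$ put
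\[
\deg V=-\sum_v\log\|e_1\wedge\dots\wedge e_d\|_v.
\]
In this section all points lie in fixed bounded sets, on which implied constants may depend. Then the choice of norms affects degrees by $O(1)$, and equivariant maps have bounded norm at the places in $S$. So for an exact sequence $0\to\cV'\to\cV\to\cV''\to0$ we have
\begin{equation}\label{e:exact}
\deg V\leq\deg(V\cap\cV')+\deg(\text{image of }V\text{ in }\cV'')+O(1),
\end{equation}
with equality up to $O(1)$ when $V\supset\cV'$. Note also that $\deg\fj=O(1)$.

If a point $y$ carries a flag at $x_i$, define $u_i=u_i(y)\in\mathfrak a$ by $\chi(u_i)=\deg\cL_{i,\chi}$. Let $\sigma(y)$ be the largest degree of a subspace of $\cT$ that contains $a(\fj)$. Suppose that the relative tangent bundle of a flag bundle $\pi$ is filtered by lines of degrees $d_1,\dots,d_q$ at $y$. Taking preimages and images of subspaces in~\eqref{e:exact} gives
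\begin{equation}\label{e:sigma}
\sigma(\pi y)+\sum_i d_i-O(1)\leq\sigma(y)\leq\sigma(\pi y)+\sum_i\max(0,d_i)+O(1).
\end{equation}

Finally, let $(j,z)\in\bA(\widetilde\fS)$, with $jz$ in a fixed compact subset of the locus $\Theta\neq0$. Let $\Delta$ be the positive integer prime to $N$ that generates the discriminant of the sextic $R$-algebra given by $z$. By Theorem~\ref{t:param}, the lattice $a(\fj)$ has index $\Delta$ in $\cT_z$. Hence
\begin{equation}\label{e:disc}
\sigma(j,z)=\deg\cT=\log\Delta+O(1).
\end{equation}

\subsection{Counting flags}

\begin{lemma}\label{l:line}
Let $\pi$ be the $\PP^1$-bundle that enlarges $I_i$ from $\emptyset$ to $\{j\}$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For $Y\geq0$, each fibre has $O(e^Y)$ points with $\alpha_j(u_i)\leq Y$.
\item Suppose that $u=u_i(y)$ satisfies $\alpha_j(u)\geq0$. Then the fibre through $y$ has a point $y'$ with $u_i(y')$ within $O(1)$ of the segment~\eqref{e:segment}. In particular $\alpha_j(u_i(y'))\leq O(1)$. The vectors $u_{i'}$ with $i'\neq i$ change by $O(1)$.
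\end{enumerate}
\end{lemma}

\begin{proof}
A fibre with a rational point is isomorphic to $\PP^1_R$. At the places in $S$ the bundle is locally trivial, and we are in a bounded set. So the points of the fibre are the primitive vectors $\pm e$ of a Euclidean lattice of rank two and covolume one, and the degree of the relative tangent line is $\alpha_j(u_i)=\log|e|^2+O(1)$. Such a lattice has $O(e^Y)$ primitive vectors with $|e|^2\leq e^Y$, which is (i).

For (ii), let $y$ correspond to $e$ and let $y'$ correspond to a shortest vector $e'$. Then $|e'|\ll1$, and either $e'=\pm e$ or $|e||e'|\geq1$. Hence
\[
-\alpha_j(u)-O(1)\leq\alpha_j(u_i(y'))\leq O(1).
\]
The bundles $\cL_{i,\chi}$ with $(\chi,\alpha_j)=0$, and all $\cL_{i',\chi}$ with $i'\neq i$, are pulled back from the base. Their degrees therefore change by $O(1)$.
\end{proof}

Put $\Lambda(u)=\sum_{\alpha>0}\max(0,\alpha(u))$, the sum being over the positive roots of $G$.

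\begin{lemma}\label{l:count}\
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item There is an absolute constant $C$ with the following property. For $Y\geq0$, each fibre of a flag bundle as in Lemma~\textup{\ref{l:bun}(ii)} has $O(e^{CY})$ points with $\alpha_j(u_i)\leq Y$ for all $j\in I_i'$.
\item Fix $\epsilon>0$ and let $0\leq Y\ll\log X$. Each fibre of $\cY\to\cW$ has $O(e^YX^\epsilon)$ points with $\Lambda(u_3)\leq Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\fg'$ be the adjoint bundle of the $G_{I_i'}$-torsor and let $q$ be its number of positive roots. A flag is determined by the line $\det\mathfrak n\subset\bigwedge^q\fg'$, where $\mathfrak n$ is the nilradical. The flag filters $\bigwedge^q\fg'$ by lines $\det\mathfrak n\otimes\cL_{i,\beta}$, with $\beta$ a sum of simple roots. So no line has degree larger than $\deg\det\mathfrak n+C'Y+O(1)$, with $C'$ absolute. In other words, $\det\mathfrak n$ is spanned by a lattice vector at most $O(e^{C'Y})$ times as long as the shortest one. There are $O(e^{CY})$ such vectors.

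(ii) Fix a small $\eta>0$. Starting from a given point, apply Lemma~\ref{l:line}(ii) as long as $\alpha_j(u_3)>\eta\log X$ for some $1\leq j\leq8$. The function $\Lambda(u)-\max(0,\alpha_j(u))$ is convex and invariant under the reflection in $\alpha_j$. Hence such a step lowers $\Lambda(u_3)$ by at least $\alpha_j(u_3)-O(1)$. The process therefore stops after $O(1)$ steps, and the values $\alpha_j(u_3)$ used have sum at most $Y+O(1)$.

By (i) there are $O(X^{C\eta})$ possible end points. There are $(\log X)^{O(1)}$ choices for the indices $j$ and the integer parts of the values used. For each choice, Lemma~\ref{l:line}(i) gives $O(e^Y)$ ways to reverse the process.
\end{proof}

\subsection{Two marked points}

\begin{lemma}\label{l:two}
Let $Z=\widetilde\cU$ with $\cU\subset\cW$ of finite type. Fix $C>0$ and let $Y\leq C\log X$. In a bounded subset of $\bA(Z)$, the points with $\sigma\leq Y$ and $|u_1|\leq C\log X$ have mass $\ll e^Y(\log X)^{O(1)}$.
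\end{lemma}

\begin{proof}
By Lemma~\ref{l:bun}(v) we may restrict to points with $z\in J(\Q)z_0$ for a fixed $z_0$. Let $H_0=T\ltimes U'$ be its stabiliser, with Lie algebra $\fh_0$, and let $\Omega=J/H_0\subset Z$ be its orbit. Put $d=\dim\Omega$, and write $\mathbb A_\Q$ for the adeles.

Strong approximation gives $J(\mathbb A_\Q)=J(\Q_S)\prod_{p\notin S}J(\Z_p)\cdot J(\Q)$. Our points are therefore identified with the $j\in J(\mathbb A_\Q)/H_0(\Q)$ such that $j_pz_0\in Z(\Z_p)$ for all $p\notin S$, taken modulo $\prod_{p\notin S}J(\Z_p)$. Under this identification mass is Haar measure.

\emph{Disintegration.} Let $\nu_v$ be the measure on $\Omega(\Q_v)$ given by the norms on $\cT$; for $p\notin S$ we consider only points in $Z(\Z_p)$. For $p\notin S$ we give $J(\Z_p)$, $H_0(\Z_p)$ and $\Omega(\Z_p)$ measure one, which rescales $\nu_p$ by a factor $\asymp1$. Let $\xi$ generate $\bigwedge^d(\fj/\fh_0)$. The quotient of Haar measure on $J(\Q_v)$ by left Haar measure on $H_0(\Q_v)$ gives $j_v\xi$ volume one, so it equals $\nu_v/\|j_v\xi\|_v$. Moreover
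\[
\prod_v\|j_v\xi\|_v^{-1}=e^{\deg a(\fj)}\leq e^Y.
\]
Left Haar measure on $H_0$ is $dt\,du'$ in the coordinates $tu'$. The quotient $U'(\mathbb A_\Q)/U'(\Q)$ has volume one, and $t$ translates $u_1$ by $\pm\log|t|$. So in each fibre $H_0(\mathbb A_\Q)/H_0(\Q)$ the condition on $u_1$ cuts out a set of measure $O((\log X)^8)$. It remains to show that our points project to a set of $\prod_v\nu_v$-measure $(\log X)^{O(1)}$.

\emph{Bad primes.} Call $p\notin S$ bad if $j_pz_0$ reduces to a point of $\overline\Omega\setminus\Omega$. At such a point $a$ has rank less than $d$, so the image of the lattice $\fj$ has index divisible by $p$ in its saturation. Hence
\[
\sum_{p\text{ bad}}\log p\leq\deg a(\fj)-\deg(\fj/\fh_0)+O(1)\leq Y+\deg\fh_0+O(1).
\]
Let $E$ be the underlying $G$-bundle. For a large fixed $c$, the spaces $H^0(\ad E\otimes\cO(cx_3))$ form a vector bundle whose fibre contains $\fh_0$. As $k$ is large, it is a sub-bundle both of $\fj\otimes\cO$ and of the bundle of $k$-jets of $\ad E$ at $x_1$. The latter is filtered by trivial bundles and the $\cL_{1,\alpha}$. By~\eqref{e:exact} we get $\deg\fh_0\leq O(\log X)$. So all bad primes are at most $X^{O(1)}$.

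\emph{Local volumes.} In affine coordinates on $Z$, at each point of $\Omega(\Q_p)\cap Z(\Z_p)$ some coordinate projection to $\A^d$ has unit Jacobian. By B\'ezout's theorem, these projections have $O(1)$ isolated points in each fibre. So each residue class modulo $p$ has $\nu_p$-measure $O(p^{-d})$. The same argument shows that $\nu_v$ is finite on compact subsets of $Z(\Q_v)$ for $v\in S$. Since $\overline\Omega\setminus\Omega$ has $O(p^{d-1})$ points over $\F_p$, the required measure is
\[
\ll\prod_{p\leq X^{O(1)}}(1+O(1/p))\ll(\log X)^{O(1)}.\qedhere
\]
\end{proof}

\subsection{The proof of Theorem~\ref{t:upper}}
Fix a small $\eta>0$. Let $r$ be the absolute constant in~\eqref{e:start} below, and take $\tau,\ell$ from Lemma~\ref{l:game}. For $0\leq j\leq8$ let $\pi_j$ be the $\PP^1$-fibration of $\cY$ that enlarges $I_3$ to $\{j\}$. Start with the preimage of $\fS$ in $\cY$, saturate it $\ell$ times under all the $\pi_j$, and then once under $\cY\to\cW$. The result is open of finite type. We choose $k$ and $N$ for these substacks and their images.

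\emph{Starting points.} Let $K$ be a field counted in the theorem. Then $\cO_K\otimes R$ is a point of $\fS(R)$. By Lemma~\ref{l:flags}, $K$ comes from a $G$-bundle on $\PP^1_\Q$ with a flag at $0$. By Lemma~\ref{l:RR} the fibre of this bundle at $-1$ is trivial. Lang's theorem and strong approximation then provide a framing over $R$, that is, a point $z\in\widetilde\fS(R)$.

The group $J(\Q_S)$ has finitely many orbits on the locus $\Theta\neq0$, all with finite stabilisers. Fix a compact subset of this locus whose interior meets every orbit. The points $(j,z)$ with $jz$ in this subset have mass $\gg1$ for each $K$. It suffices to bound their total mass.

Let $\cV$ be a fixed vector bundle on $\fS$. We claim that at these points its lines have degree at most $c\log X+O(1)$, where $c$ depends only on $\cV_\Q$. Over $BS_6$ the bundle is a representation of $S_6$, so it embeds in a sum of copies of the sixth tensor power of the universal algebra. After multiplication by some $\Theta^c$ this map extends to $\fS$. A non-zero element of $\cO_K^{\otimes6}$ has an image in $\CC$ of modulus at least one, so lines in $K^{\otimes 6}$ have degree at most $O(1)$. The claim now follows from~\eqref{e:disc}.

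Apply the claim to the bundles $\bigwedge^q\fg'$ from the proof of Lemma~\ref{l:count}. We may then lift each point to a point $y_0$ over $\cY$ for which the sum of the degrees of the three lines $\det\mathfrak n$ is within one of its supremum. By Lemma~\ref{l:line}(ii), every simple root of $G_{\hat1},G_{\hat2},G_{\hat5}$ is at most $O(1)$ on the corresponding $u_i(y_0)$. The sum of the positive roots takes the value $-\deg\det\mathfrak n\geq-c\log X-O(1)$. As the simple roots span, we deduce from this, \eqref{e:sigma} and~\eqref{e:disc} that for large $X$
\begin{equation}\label{e:start}
|u_i(y_0)|\leq r\log X,\qquad\sigma(y_0)\leq\log X+O(1),
\end{equation}
where $r$ is absolute.

\emph{Descent.} Play the game of Lemma~\ref{l:game} with position $u_3/\log X$, the replies being given by Lemma~\ref{l:line}(ii). This is allowed for large $X$. We obtain points $y_0,\dots,y_q$ with $q\leq\ell$, where $y_{i-1}$ and $y_i$ lie in the same fibre of some $\pi_{j_i}$. Put $d_i=\alpha_{j_i}(u_3(y_{i-1}))\geq0$. Two applications of~\eqref{e:sigma} give
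\[
\sigma(y_i)\leq\sigma(\pi_{j_i}y_i)+O(1)\leq\sigma(y_{i-1})-d_i+O(1).
\]
At the end $\alpha_j(u_3(y_q))\geq-\eta\log X$ for $1\leq j\leq8$. Hence $\Lambda:=\Lambda(u_3(y_q))$ exceeds $\sum_{\alpha>0}\alpha(u_3(y_q))$ by at most $C\eta\log X$, with $C$ absolute. Let $w$ be the image of $y_q$ over $\cW$. Using~\eqref{e:sigma} once more, we find
\begin{equation}\label{e:budget}
\sigma(w)+\Lambda+\sum_i d_i\leq(1+C\eta)\log X+O(1).
\end{equation}
We also have $|u_1(w)|\ll\log X$.

\emph{Counting.} All choices above are among countably many possibilities, so they can be made measurably. Divide the starting points into $(\log X)^{O(1)}$ classes according to $q$, the $j_i$, and the integer parts of the $d_i$ and of $\Lambda$. In one class, let $\mathfrak m_i$ be the mass of the set of the $y_i$, and let $\mathfrak m$ be the mass of the set of the $w$.

The sets of the $y_{i-1}$ and of the $y_i$ have the same image under $\pi_{j_i}$. So Lemma~\ref{l:line}(i) gives $\mathfrak m_{i-1}\ll e^{d_i}\mathfrak m_i$. Lemma~\ref{l:count}(ii) gives $\mathfrak m_q\ll e^\Lambda X^\eta\mathfrak m$. Finally, Lemma~\ref{l:two} and~\eqref{e:budget} give
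\[
\mathfrak m\ll X^{1+C\eta}e^{-\Lambda-\sum_i d_i}(\log X)^{O(1)}.
\]
The total mass of the starting points is thus $\ll X^{1+(C+2)\eta}$. As $\eta$ is arbitrary, this proves Theorem~\ref{t:upper}. \qed

\section{Lower bounds}\label{s:lower}

\subsection{A chart}
We use the notation of \S\ref{s:mixing}, and write $t$ for the coordinate on $\PP^1$. The parahoric of type $\hat1$ at $\infty$ contains $t^e\fg_i$ precisely when $e\leq i/2$. So the trivial torsor in $\Bun(\hat1,\hat0,\hat0)$ has automorphism group
\[
H=P\ltimes\exp(t\fg_2),
\]
of dimension $184$. The stack has dimension $-184$, so this point is open. Evaluation at $t=0$ and $t=1$ embeds $H$ in $G\times G$. We have $H=W\rtimes L$, with $L$ embedded diagonally and
\[
W=\{(u,vu):u\in U,\ v\in U_2\}.
\]

Put $F=G/B\times G/B$. Then $[F/H]$ is open in $\Bun(\hat1,\emptyset,\emptyset)$, and we obtain a smooth $H$-invariant morphism $F\to\cX$. Let $F^\circ$ be the preimage of $BS_6$, and let $\Sigma$ be the complement of the preimage of $\fS$. By Theorem~\ref{t:param}, $\Sigma$ has codimension at least two. We spread out as in \S\ref{s:mass}, so that this remains true modulo every $p\notin S$. A point $y\in F(\Q)=F(\Z)$ that avoids $\Sigma$ modulo every $p\notin S$ defines a sextic ring $\cO_y\in\fS(R)$.

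\begin{lemma}\label{l:chart}\
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The group $H$ acts properly on $F^\circ$.
\item Every sextic \'etale $\Q_v$-algebra is the image of a non-empty open subset of $F^\circ(\Q_v)$.
\item For $p\notin S$, the proportion of $y\in F(\Z/p^2\Z)$ with $y\bmod p\in\Sigma$ or $\Theta(y)=0$ is $O(p^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stack $[F^\circ/H]$ is open and dense in a flag bundle over $BS_6$. It therefore has finite diagonal, which is (i).

By Lemma~\ref{l:flags}, the fibre of this flag bundle over a given $\Q_v$-algebra has a Zariski dense set of $\Q_v$-points. So one of them lies in $[F^\circ/H]$. The corresponding $H$-torsor comes from an $L$-torsor, whose induced $G$-torsor has a flag and is thus trivial. As $L$ is a Levi subgroup, the $L$-torsor is trivial too, and our point lifts to $F^\circ(\Q_v)$. The algebra is locally constant on $F^\circ(\Q_v)$, which gives (ii).

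Part (iii) holds because $\Sigma$ has codimension at least two and the divisor $\Theta=0$ is smooth outside $\Sigma$.
\end{proof}

Let $s=X^{-1/120}$, and note that $\Ad\varpi(s)$ has determinant $s^{64+2\cdot28}=X^{-1}$ on the Lie algebra $\fh$ of $H$. Fix a bounded fundamental domain $\mathcal F$ for $W(\Z)\backslash W(\R)$ and a small compact neighbourhood $\mathcal B$ of the identity in $L(\R)$. The set
\[
\mathcal R=\mathcal F\,\mathcal B\,\varpi(s)\subset H(\R)
\]
injects into $H(\Z)\backslash H(\R)$, and its left Haar measure is $\asymp X$.

The variety $F$ is the fibre over the framed trivial torsor, whose stabiliser in $J$ is $H$. So a pair $(h,y)\in\mathcal R\times F(\Q)$ defines a point $(j,y)$ as in \S\ref{s:mass}, with $j_\infty=h^{-1}$ and $j_p=1$ for the primes $p\in S$.

\begin{lemma}\label{l:mult}
Fix $C>0$ and a compact set $\mathcal C\subset F^\circ(\Q_S)$. Call $(h,y)$ admissible if $jy\in\mathcal C$, if $|u_2|,|u_3|\leq C$, and if $y$ avoids $\Sigma$ modulo every $p\notin S$.
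\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For admissible $(h,y)$, the discriminant $\Delta$ of $\cO_y$ satisfies $\Delta\asymp X$.
\item For a given ring $\cO$, the set of $h\in\mathcal R$ that belong to an admissible pair with $\cO_y\cong\cO$ has measure $O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We compute the degree of the tangent space at $(j,y)$ in two ways. The flag bundle over $\cX$ and~\eqref{e:disc} give $\log\Delta+O(1)$. The flag bundle over $\Bun(\hat1,\hat0,\hat0)$ gives
\[
\deg(\fj/\fh)+O(1)=\log\left|\det\left(\Ad(h^{-1})|_\fh\right)\right|+O(1)=\log X+O(1).
\]

(ii) After translating by $J(R)$, all the pairs in question lie over the same $z\in\widetilde\fS(R)$. The points $jz$ lie in a fixed compact subset of the locus $\Theta\neq0$, where stabilisers are finite. So any two of the elements $j$ differ by a bounded factor on the left. By Lemma~\ref{l:count}(i), only $O(1)$ pairs of flags over $z$ can occur.

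If $(h,y)$ and $(h',y')$ give the same flags, then $y'=\gamma y$ for some $\gamma\in H(R)$. By Lemma~\ref{l:chart}(i), $\gamma$ is bounded at the primes in $S$, and $h^{-1}\gamma^{-1}h'$ lies in a fixed compact set $\mathcal C'\subset H(\R)$. The first condition confines $\gamma$ to finitely many cosets $H(\Z)\gamma_i$. Hence $h'\in\bigcup_iH(\Z)\gamma_ih\mathcal C'$. This set has measure $O(1)$ in $H(\Z)\backslash H(\R)$.
\end{proof}

\subsection{Level of distribution}
Normalise Haar measure on $G(\R)$ so that $G(\Z)$ has covolume one. Write $\mathbb E_h$ for the average over $h\in\mathcal R$.

\begin{lemma}\label{l:level}
There are absolute constants $C,\kappa>0$ with the following property. Let $\Phi=\Phi'\otimes\Phi''$ with $\Phi',\Phi''\in C_c^\infty(G(\R))$, and let $\mathcal E\subset G(\Z/m\Z)^2$ be left $W(\Z)$-invariant. Then
\[
\mathbb E_h\sum_{\substack{\gamma\in G(\Z)^2\\ \gamma\bmod m\in\mathcal E}}\Phi(\gamma^{-1}h)
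=\frac{\#\mathcal E}{\#G(\Z/m\Z)^2}\int\Phi+O_\Phi(m^CX^{-\kappa}).
\]
\end{lemma}

\begin{proof}
For $c\in G(\Z/m\Z)$, the function $g\mapsto\sum_{\gamma\equiv c}\Phi'(\gamma^{-1}g)$ lives on $G(m)\backslash G(\R)$ and has $\mathcal S$-norm $O(1)$. Since $G(\Z)$ surjects onto $G(\Z/m\Z)$, its mean is $\int\Phi'/\#G(\Z/m\Z)$. The same holds for $\Phi''$. By the invariance of $\mathcal E$, we may replace the average over $\mathcal F$ by the average over $[U]_m\times[U_2]_m$.

It therefore suffices to prove, for two such functions $f,f'$ and $x=b\varpi(s)$ with $b\in\mathcal B$, that
\begin{equation}\label{e:joint}
\int_{[U]_m}\int_{[U_2]_m}f(ux)f'(vux)\,dv\,du=\int f\int f'+O(m^CX^{-\kappa}).
\end{equation}
The constant part of $f'$ is handled by Lemma~\ref{l:mix}(ii), so we may assume that $\int f'=0$.

For $Y\geq1$ let $f^\flat(g)$ be the average of $f'(g\exp\zeta)$ over $\zeta\in\fg_2(\R)$ with $|\zeta|\leq Y$. Then $\mathcal S(|f^\flat|^2)\ll Y^{O(1)}$, and Lemma~\ref{l:mix}(i) gives $\int|f^\flat|^2\ll Y^{-\kappa'}$ for some $\kappa'>0$. Since $ux$ normalises $U_2(\R)$, the inner integral in~\eqref{e:joint} does not change when $f'$ is replaced by $f^\flat$. By Cauchy's inequality and Lemma~\ref{l:mix}(ii), the square of the left-hand side of~\eqref{e:joint} is
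\[
\ll\int_{[U]_m}|f^\flat(ux)|^2\,du\ll Y^{-\kappa'}+m^Cs^\kappa Y^{O(1)}.
\]
We conclude by taking $Y$ to be a small power of $X$.
\end{proof}

\subsection{The proof of Theorem~\ref{t:lower}}
Enlarge $S$ until the proportions in Lemma~\ref{l:chart}(iii) have sum less than $1/2$ over $p\notin S$. For the primes in $S\setminus S_0$ prescribe unramified algebras $K_p$, including three with splitting types $(6)$, $(5,1)$ and $(2,1,1,1,1)$. If $\infty\notin S_0$, prescribe any $K_\infty$. A sextic $\Q$-algebra with these completions is an $S_6$-field.

By Lemma~\ref{l:chart}(ii), for each prime $p\in S$ there is a non-empty compact open $H(\Z_p)$-invariant set $\mathcal C_p\subset F^\circ(\Q_p)$ on which the algebra is $K_p$. Also choose a smooth non-zero function $0\leq\varphi\leq1$ on $F(\R)$ that is a product of functions on the two factors and is supported where the algebra is $K_\infty$.

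Let $\mathcal K$ be a maximal compact subgroup of $G(\R)^2$; it acts transitively on $F(\R)$. Fix a non-negative, right $\mathcal K$-invariant product function $\psi\in C_c^\infty(G(\R)^2)$ of integral one. Identify the open Bruhat cell of $F$ with $\A^{240}_\Z$, and let $M$ be a large integer, to be fixed below.

Consider triples
\[
(h,\gamma,a)\in\mathcal R\times G(\Z)^2\times(\Z\cap[1,M])^{240},
\]
and attach to each the point $y=\gamma a\in F(\Z)$ and the weight $\psi(\gamma^{-1}h)\varphi(h^{-1}y)$. The \emph{total weight} of a set of triples is obtained by summing over $\gamma,a$ and applying $\mathbb E_h$.

\emph{Small primes.} The weight equals $\Phi_a(\gamma^{-1}h)$, where $\Phi_a(g)=\psi(g)\varphi(g^{-1}a)$. By the invariance of $\psi$, the integral of $\Phi_a$ is the $\mathcal K$-invariant mean of $\varphi$, whatever $a$ is. Moreover $G(\Z/m\Z)^2$ acts transitively on $F(\Z/m\Z)$. So Lemma~\ref{l:level} shows that the triples with $y\in\mathcal C_p$ for all primes $p\in S$ have total weight $(c+o(1))M^{240}$ as $X\to\infty$, where $c>0$ does not depend on $M$.

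For each prime $p\notin S$ with $p\leq X^\delta$, apply Lemma~\ref{l:level} again, adding the condition modulo $p^2$ from Lemma~\ref{l:chart}(iii). If $\delta>0$ is a small absolute constant, the error terms have sum $o(1)$. Hence total weight at least $(c/2+o(1))M^{240}$ remains after we also impose
\begin{equation}\label{e:small}
y\bmod p\notin\Sigma\quad\text{and}\quad p^2\nmid\Theta(y)\qquad(p\notin S,\ p\leq X^\delta).
\end{equation}

\emph{Large primes.} If $\psi(\gamma^{-1}h)\neq0$, then $\gamma$ has entries of size $X^{O(1)}$. So Lemma~\ref{l:sieve} applies to $\gamma^{-1}\Sigma\cap\A^{240}$. As $\sum_\gamma\psi(\gamma^{-1}h)\ll1$, the triples for which $y$ meets $\Sigma$ modulo some $p>X^\delta$ have total weight $O(M^{239})$, with an implied constant independent of $M$. We now fix $M$ so large that this is less than $cM^{240}/4$, and we discard these triples.

\emph{Counting rings.} The remaining triples have total weight $\gg1$, and each $h$ carries weight $O(1)$. So the $h$ that occur form a set of measure $\gg X$.

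The pairs $(h,y)$ that occur are admissible in the sense of Lemma~\ref{l:mult}, for a fixed $C$ and $\mathcal C$. Indeed, the bundles $\cL_{2,\chi}$ and $\cL_{3,\chi}$ on $F$ are $G\times G$-equivariant over $\Z$. Their degrees can thus be computed at $a$, with the real norm moved by $h^{-1}\gamma$. Here $a$ lies in a fixed finite set and $h^{-1}\gamma$ in a fixed compact set, so $u_2$ and $u_3$ are bounded.

By Lemma~\ref{l:mult} we obtain $\gg X$ pairwise non-isomorphic rings $\cO\in\fS(R)$ of discriminant $\Delta\asymp X$. Each is an $R$-order in a sextic $S_6$-field $K$ with the prescribed completions.

\emph{From rings to fields.} Let $p\notin S$. By the definition of $\fS$, the ring $\cO\otimes\Z_p$ is either \'etale, or the product of an \'etale algebra of rank four and a quadratic order. As $p$ is odd, it follows that $p^2\nmid\Delta_K$. It also follows that $\cO\otimes\Z_p$ is determined by $K$, its index, and the choice of a quadratic factor of $K\otimes\Q_p$. There are at most $15$ such factors. So $K$ contains at most $15^{\omega(m)}$ of our rings with index $m$, where $\omega(m)$ is the number of primes dividing $m$, and for these $|\Delta_K|\ll X/m^2$.

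By~\eqref{e:small}, either $m=1$ or $m>X^\delta$. By Theorem~\ref{t:upper}, the number of rings of the second kind is
\[
\ll\sum_{X^\delta<m\ll X^{1/2}}15^{\omega(m)}\left(\frac X{m^2}\right)^{1+\delta/4}\ll X^{1-\delta/2}.
\]
Hence $\gg X$ of our rings are maximal orders. They give $\gg X$ distinct fields with $|\Delta_K|\ll X$, and these fields are unramified at the primes in $S\setminus S_0$. Rescaling $X$ by a constant completes the proof. \qed

\subsection{The proof of Theorem~\ref{t:unram}}
Apply Theorem~\ref{t:lower} with $S_0=\{\infty\}$, taking $K_\infty=\R^6$ for the first sum and $K_\infty=\R^4\times\CC$ for the second. Let $K$ be one of the resulting fields and let $\widetilde K$ be its Galois closure. The quadratic subfield $k=\Q(\sqrt{\Delta_K})$ has discriminant $\Delta_K$, which has the required sign.

As $\Delta_K$ is squarefree, every non-trivial inertia group of $\widetilde K/\Q$ at a finite prime is generated by a transposition. By our choice of $K_\infty$, complex conjugation is trivial or a transposition. None of these groups meets $A_6$ non-trivially, so $\widetilde K/k$ is unramified at all places. Each $\widetilde K$ contains only two isomorphism classes of sextic fields, and the theorem follows. \qed

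\end{document}
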